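\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\Mbar}{\overline{\mathcal M}_{g,n}}
\newcommand{\Ums}{\mathcal U^{\mathrm{ms}}}
\newcommand{\Ucan}{\mathcal U^{\mathrm{can}}}
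\newcommand{\Ncan}{\mathcal N^{\mathrm{can}}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title{The canonical compactification of strata of differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compactify the projectivized strata of abelian differentials by a
Deligne--Mumford stack with toroidal boundary and ample log canonical class.
This compactification is the log canonical model of the stratum, and so it is
determined by the stratum alone. It is also a moduli space. Its objects arise from
multi-scale differentials by keeping only the comparisons of scales that the
nodes and the global residue condition require. The moduli space of multi-scale
differentials is a log \'etale modification of it, hence a good log minimal model.
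The construction works in characteristic zero and in every characteristic larger
than the sum of the orders of the zeros.

Over the complex numbers we obtain a toroidal compactification with ample log
canonical class for every linear submanifold, in particular for every
$\mathrm{GL}_2^+(\RR)$-orbit closure. The singularities cannot be avoided: no
stratum of genus at least four has a normal crossing compactification with ample
log canonical class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our aim is to find the compactification of the projectivized stratum
$\cH=\PP\Omega\cM_{g,n}(\mu)$ of abelian differentials of type
$\mu=(m_1,\dots,m_n)$ that is singled out by $\cH$ itself. Bainbridge, Chen,
Gendron, Grushevsky and M\"oller \cite[Theorem~1.2]{LMS} compactified $\cH$ by the
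moduli space $\cB=\PP\Xi\Mbar(\mu)$ of multi-scale differentials. Like $\Mbar$,
this is a modular orbifold with normal crossing boundary. But $\Mbar$ has one more
property. Its log canonical class is ample, so that it can be recovered from
$\cM_{g,n}$ without any reference to curves. We will see that $\cB$ lacks this
property for every stratum of genus $g\geq3$, and we construct a smaller modular
compactification that has it.

Recall that a multi-scale differential lives on a stable pointed curve $X$, with
dual graph $\Gamma=(V,E)$. It consists of a \emph{twist} $\kappa$ prescribing
orders at the nodes, a \emph{level structure} ordering all the vertices, a
\emph{twisted differential} $\eta=(\eta_v)_{v\in V}$, and a \emph{prong-matching}.
The level structure serves two purposes. It determines, by the global residue
condition and the residue theorem, a linear subspace $R\subset\CC^E$ that must
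contain the vector of residues of $\eta$ at the nodes. We call $R$ the
\emph{residue space}. The level structure also tells which of the $\eta_v$ are
rescaled together.

We will let the residue space serve both purposes. Assign every edge to its lower
end. The \emph{blocks} of $(\kappa,R)$ are the parts of the finest partition of
$V$ that keeps the two ends of each horizontal edge together and along which $R$
splits as a direct sum. Each level is a union of blocks.

\begin{df}\label{df:csd}
A \emph{canonically scaled differential of type $\mu$} on a stable pointed curve is
given by
\begin{itemize}
\item[(i)] a twist $\kappa$, and a subspace $R$ that is the residue space of at
least one level structure compatible with $\kappa$,
\item[(ii)] a twisted differential with the orders given by $\mu$ and $\kappa$ and
with residue vector in $R$,
\item[(iii)] a prong-matching at every vertical node.
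\end{itemize}
These data are taken up to a common scalar and up to the \emph{block rotation
torus}, which rescales the blocks independently and turns the prong-matchings along
(Section~\ref{sec:tori}).
\end{df}

Let $M^+$ be the sum of the positive entries of $\mu$ and let
$\Lambda=\ZZ[1/M^+!]$. Grushevsky, Holmes and M\"oller \cite{GHM} have extended
$\cB$ to a smooth proper stack over $\Lambda$ with relative normal crossing
boundary. We keep the name $\cB$ for it and work over the same base.

\begin{thm}[Main theorem]\label{thm:main}
There is a proper Deligne--Mumford stack $\cC$ over $\Lambda$, with a representable
map to $\Mbar$, that has the following properties.
\begin{enumerate}
\item The stratum $\cH$ is open in $\cC$ and dense in every fiber, and the boundary
$D=\cC\setminus\cH$ is toroidal over $\Lambda$.
\item The bundle $\Omega^1_{\cC/\Lambda}(\log D)$ is nef on every fiber, and its
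determinant $K_\cC+D$ is ample. In particular, the coarse space of $\cC$ is
projective over $\Lambda$.
\item The geometric points of $\cC$ are the canonically scaled differentials of
type~$\mu$. Over $\CC$, it is the moduli stack of families of such differentials
(Definition~\ref{df:family}).
\item There is a proper log \'etale forgetful map $\cB\to\cC$ that is the identity
on $\cH$. Consequently the logarithmic cotangent bundle of $\cB$ is nef, and its
log canonical class is semiample and big.
\end{enumerate}
\end{thm}

A boundary stratum of $\cC$ with $b$ blocks and $a$ horizontal nodes has
codimension $b-1+a$.

Over $\CC$, the first two properties are not special to strata. By a \emph{linear
submanifold} we mean the normalization of an irreducible closed algebraic substack
of $\cH_\CC$ whose cone is locally a finite union of linear subspaces in period
coordinates. Examples are the components of strata, the projectivized
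$\mathrm{GL}_2^+(\RR)$-orbit closures of holomorphic differentials
\cite{EMM,Filip}, and the loci of canonical covers of $k$-differentials \cite{CMS}.

\begin{thm}[Linear submanifolds]\label{thm:linear}
Every linear submanifold $\cN$ has a toroidal Deligne--Mumford compactification
$\Ncan\to\Mbar$ with nef logarithmic cotangent bundle and ample log canonical
class. If $\cN$ is a component of $\cH_\CC$, then $\Ncan$ is its closure in
$\cC_\CC$.
\end{thm}

One would like to have ampleness and normal crossings at the same time. The last
theorem shows that our compactification is the only candidate, and that this wish
cannot be met.

\begin{thm}[Minimality and optimality]\label{thm:optimal}
We work over $\CC$ and assume that $\cH$ is not empty.
\begin{enumerate}
\item Let $(Y,\Delta)$ be any toroidal Deligne--Mumford compactification of a linear
submanifold~$\cN$. The coarse space of $\Ncan$ is
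$\Proj\bigoplus_m H^0(Y,m(K_Y+\Delta))$. If $K_Y+\Delta$ is nef, then the identity
of $\cN$ extends to a morphism from $Y$ to this space, and $K_Y+\Delta$ is the
pullback of the log canonical class of $\Ncan$.
\item If $g\geq3$, then $\cB\to\cC$ contracts a divisor.
\item If $g\geq4$, then $\cH$ has no compactification by an orbifold with normal
crossing boundary and ample log canonical class.
\end{enumerate}
\end{thm}

In genus zero, (1) gives $\cC_\CC=\overline{\cM}_{0,n}$ for every $\mu$. Parts (2)
and (3) concern the whole stratum and not each of its components, and we do not
classify the strata with $1\leq g\leq3$ for which the conclusion of (3) holds. Some
primes have to be inverted in Theorem~\ref{thm:main}, since strata can be
non-reduced in small characteristic \cite[Section~5.5]{GHM}.

\medskip
\paragraph{\bf Other compactifications}
Projectivity of the coarse space of $\cB_\CC$ was proved in \cite{CCM}, and again in
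\cite{Tale}. The latter paper embeds $\cB_\CC$ in the stack of logarithmic rubber maps of
Marcus--Wise \cite{MW}. This embedding and its arithmetic version \cite{GHM} are
our starting point. The incidence variety compactification receives a map from
$\cB$ but in general not from $\cC$, see Section~\ref{sec:optimal}. The closure of a
linear submanifold in $\cB_\CC$ has locally toric branches by
Benirschke--Dozier--Grushevsky \cite{BDG}, and logarithmic Chern classes were
computed in \cite{CMZ,CMS}.

For subvarieties of tori, the use of the logarithmic Gauss map to study log canonical
compactifications goes back to Hacking--Keel--Tevelev \cite{HKT} and Luxton--Qu
\cite{LQ}. Here $\cM_{g,n}$ takes the place of the torus. Log abundance in
characteristic zero has recently been announced \cite{Abundance}. It would deduce
semiampleness from nefness over $\CC$, without identifying the model. We do not use
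it.

\medskip
\paragraph{\bf Notions and techniques}
The proofs have three ingredients.

\smallskip
\emph{Residue cones.} Amini--Esteves--Garcez \cite{AEG} showed that the residue spaces
of a graph are degenerations of its space of flows, and that they correspond to the
faces of a polytope. In Section~\ref{sec:tori} we adapt this to marked poles and use
it to coarsen the fan underlying $\cB$. In Section~\ref{sec:construction} we show
that $\cB$ descends to the coarser fan and stays toroidal.

\smallskip
\emph{Positivity.} The logarithmic cotangent bundle of $\Mbar$ is nef, see
Arapura--Mese--Patel \cite[Theorem~6.1]{AMP}. In Section~\ref{sec:positivity} we
prove a uniform strict version in every characteristic. It reduces ampleness to the
finiteness of the logarithmic Gauss map. That map is finite on $\cC$ because the
residue space can be read off from the tangent space.

\smallskip
\emph{The logarithmic affine structure.} Period coordinates define a connection with
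logarithmic poles, for which linear submanifolds are totally geodesic. In
Section~\ref{sec:linear} we combine this with a criterion of Bergner \cite{Bergner}
for a pair to be toroidal.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation and background}\label{sec:notation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section fixes notation and states what we use from \cite{LMS,Tale,GHM}.
Throughout, $k$ is an algebraically closed field of characteristic zero or
$p>M^+$, and $\chi=2g-2+n>0$.

\subsection{Toroidal boundaries}
A boundary is \emph{toroidal} if locally there is a smooth map to an affine toric
variety under which it is the preimage of the toric boundary. Over $\CC$ we allow
analytic charts. The logarithmic cotangent sheaf is then locally free, and a log
\'etale map identifies these sheaves. A line bundle on a stack is \emph{ample} if a
power of it descends to an ample bundle on the coarse space. For the universal curve
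$\pi$, with divisor of marked points $\mathcal Z$, we have
\[
\cQ:=\Omega^1_{\Mbar}(\log\partial\Mbar)=\pi_*\,\omega_\pi^{\otimes2}(\mathcal Z).
\]

Let $W$ be a small \'etale chart of $\Mbar$ at a curve with dual graph
$\Gamma=(V,E)$. The smoothing parameters of the nodes give a smooth map
$W\to\Aff^E$. Over the preimage of the origin we have the $\Gm^E$-bundle $N_\Gamma$
of normal vectors with no zero entry. Its points are pairs $(X,\nu)$, where
\[
\nu_e\in (T_{q_e^+}\otimes T_{q_e^-})\setminus\{0\}\qquad(e\in E)
\]
and $q_e^\pm$ are the two preimages of the node $e$. The logarithmic tangent space
of $\Mbar$ at $X$ is $T_{(X,\nu)}N_\Gamma$ for any $\nu$, these spaces being identified
with each other by the action of $\Gm^E$.

For a rational cone $\sigma\subset\RR^E_{\geq0}$, let $\sigma^\circ$ be its relative
interior and $T_\sigma\subset\Gm^E$ the subtorus whose cocharacters are the lattice
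points in its span. A fan in $\RR^E_{\geq0}$ gives a toric variety over $\Aff^E$. In its
pullback to $W$, a cone with $\sigma^\circ\subset\RR_{>0}^E$ contributes the stratum
$N_\Gamma/T_\sigma$.

\subsection{Twists and height functions}
A \emph{twist} $\kappa$ assigns to every edge its ends $e^+,e^-$ and an integer
$\kappa_e\geq0$. It prescribes the order $\pm\kappa_e-1$ at $q_e^\pm$. These orders and
the $m_j$ must add up to $2g_v-2$ on each component $X_v$ of the normalization. The
edge is \emph{horizontal} if $\kappa_e=0$, in which case its orientation is an auxiliary
choice, and \emph{vertical} otherwise. Let $\sigma_\kappa$ be the cone of all
$\ell\in\RR^E_{\geq0}$ for which there is a \emph{height function} $h\colon V\to\RR$ with
\[
h(e^+)-h(e^-)=\kappa_e\ell_e\qquad(e\in E).
\]
We only consider twists for which $\sigma_\kappa$ meets $\RR^E_{>0}$. Up to a constant,
$h$ is a linear function of~$\ell$. For $\ell\in\sigma_\kappa^\circ$ the order of the values
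of $h$ is a level structure compatible with $\kappa$. The hyperplanes $h(v)=h(w)$ cut
$\sigma_\kappa$ into \emph{level cones}.

The faces of $\sigma_\kappa$ are the cones of twists obtained by contracting edges. All
these cones form fans, which glue to a separated, representable and log \'etale map
$\cU\to\Mbar$, see \cite{Holmes,MW}. The stack $\cU$ parameterizes stable log curves with
a height function. Subdividing into level cones and extracting roots of the level
parameters gives $\Ums\to\cU$, the part of the rubber stack with the given degrees
\cite{MW,Tale}. Locally $\Ums$ is the pullback of a smooth tame toric stack whose coarse
space is the toric variety of the level cones.

\subsection{Twisted and multi-scale differentials}
Fix a twist and work over $k$. Let $\wt P_\kappa$ be the scheme of triples $(X,\nu,\eta)$,
where $(X,\nu)\in N_\Gamma$ and $\eta=(\eta_v)$ is a collection of differentials with the
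prescribed orders that satisfies the following condition at every node. If $u_\pm$ are
local coordinates at $q_e^\pm$, if $\eta$ has leading terms
$\pm a_\pm u_\pm^{\pm\kappa_e}du_\pm/u_\pm$, and if
$\nu_e=c\,\partial_{u_+}\otimes\partial_{u_-}$, then
\begin{equation}\label{eq:match}
a_-=c^{\kappa_e}a_+ .
\end{equation}
At a horizontal node this says that the residues are opposite. At a vertical node it says
that the dual of $\nu_e$ is a prong-matching. Equivalently, $\eta$ trivializes a line bundle
of multidegree zero on $X$ that is glued by means of $\nu$. Hence
$P_\kappa=\wt P_\kappa/\Gm$ is a closed subscheme of $N_\Gamma$. We put
\[
\res\colon\wt P_\kappa\to k^E,\qquad \res_e=\Res_{q_e^-}\eta .
\]
For a linear subspace $R\subset k^E$ let $\wt P_{\kappa,R}=\res^{-1}(R)$ and
$P_{\kappa,R}=\wt P_{\kappa,R}/\Gm$.

Call a vertex \emph{polar} if it carries a marked pole. For $\ell\in\sigma_\kappa^\circ$ with
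height function $h$, the \emph{residue space} $R_h\subset k^E$ is defined by the following
equations.
\begin{itemize}
\item[(R1)] For every non-polar vertex $v$, the sum of the $r_e$ with $e^-=v$ equals the sum
of the $r_e$ over the horizontal edges with $e^+=v$.
\item[(R2)] For every $c\in\RR$ and every connected component $Y$ of the subgraph $\{h>c\}$
that has no polar vertex, the sum of the $r_e$ with $e^+\in Y$ and $h(e^-)=c$ is zero.
\end{itemize}
The first is the residue theorem and the second is the global residue condition. The space
$R_h$ is constant on the relative interior of a level cone $\tau$, so we also write $R_\tau$.
We use two facts about multi-scale differentials.

\begin{itemize}
\item[(B1)] The stack $\cB$ is a closed substack of $\Ums$, smooth and proper over $\Lambda$.
At each point, the level parameters and the smoothing parameters of the horizontal nodes are
part of a system of local coordinates of $\cB$ over $\Lambda$.
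\item[(B2)] The stratum of $\Ums_k$ given by a level cone $\tau$ with
$\tau^\circ\subset\sigma_\kappa^\circ$ is a gerbe over $N_\Gamma/T_\tau$. Its scheme-theoretic
intersection with $\cB_k$ is the preimage of $P_{\kappa,R_\tau}/T_\tau$.
\end{itemize}
Over $\CC$, (B1) is \cite[Theorem~1.2 and Section~10]{LMS} together with
\cite[Theorem~1.1]{Tale}. Over $\Lambda$ it is \cite[Theorems~1.1 and~1.2]{GHM}. (That the
parameters are equations of the branches of the boundary can be checked in characteristic
zero, because the strata of a relative normal crossing divisor are smooth over $\Lambda$.)
Fact (B2) is the definition of $\cB$, restricted to the locus where these parameters vanish.
There, a trivialization of the twisted canonical bundle is a solution of \eqref{eq:match}, and
the residue equations \cite[(3.2)]{GHM} become (R2).

\subsection{The running example}\label{sec:example}
Let $g\geq4$. The \emph{rhombus} has vertices $v_0,v_1,v_2$ of genus one, and a vertex $v_3$ of
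genus $g-4$ that carries all marked points. Edges $e_1,e_2$ with $\kappa_e=1$ go down from $v_0$
to $v_1,v_2$. Edges $e_3,e_4$ with $\kappa_e=3$ go down from $v_1,v_2$ to $v_3$. Thus $\eta$ has type
$(0,0)$ on $v_0$, type $(2,-2)$ on $v_1$ and $v_2$, and type $(\mu,-4,-4)$ on $v_3$. The cone
\[
\sigma_\kappa=\{\ell\in\RR^4_{\geq0}:\ \ell_1+3\ell_3=\ell_2+3\ell_4\}
\]
is the cone over a quadrilateral. There are three level structures, according to the sign of
$h(v_1)-h(v_2)$. All three have the residue space $\{r_1=r_2=r_3+r_4=0\}$, and each vertex is a
block. A graph of this shape is used in \cite[Example~14.1]{LMS} to study the incidence variety
compactification.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Residue cones and block rotation tori}\label{sec:tori}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we show that the level cones with a given residue space fill out a convex cone,
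and we identify the torus of that cone.

Let $\Gamma_\infty$ be the graph obtained from $\Gamma$ by identifying all polar vertices, and let
$\Phi\subset k^E$ be its space of flows. Thus $r\in\Phi$ if and only if
$\sum_{e^+=v}r_e=\sum_{e^-=v}r_e$ at every non-polar vertex. A \emph{cotree} is the complement
$I\subset E$ of a spanning tree of $\Gamma_\infty$. The cotrees index the non-zero Pl\"ucker
coordinates of $\Phi$, over any field. We put
\[
h(I)=\sum_{e\in I}h(e^-),\qquad \varphi_\Gamma(h)=\min_I h(I),
\]
and denote by $\cI(h)$ the set of cotrees attaining the minimum. An element $\lambda\in\Gm^V$ acts
on $k^E$ by $r_e\mapsto\lambda(e^-)r_e$. In the absence of marked poles, the following lemma is due to
\cite{AEG}; compare also \cite[Section~9.1]{LMS}.

\begin{lm}\label{lm:limit}
For $\ell\in\sigma_\kappa^\circ$, the Pl\"ucker vector of $R_h$ is obtained from that of $\Phi$ by
setting all coordinates outside $\cI(h)$ to zero.
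\end{lm}

\begin{proof}
All conditions on $h$ that are involved are rational, so we may take $h$ integral. The vector
described in the lemma is then the Pl\"ucker vector of $\lim_{t\to0}t^h\Phi$. This limit is a direct
sum over the heights $c$. The summand for $c$ consists of the restrictions to the edges with $h(e^-)=c$
of the flows supported on the subgraph $\{h\geq c\}$. A function on those edges extends to such a flow
if and only if it is balanced at the non-polar vertices of height $c$ and has total outflow zero from
each component of $\{h>c\}$ without polar vertex. These are the conditions (R1) and (R2).
\end{proof}

For a residue space $R$ of the twist $\kappa$, the \emph{residue cone} $\sigma_{\kappa,R}$ is the
closure of $\{\ell\in\sigma_\kappa^\circ:R_h=R\}$. Let $G_{\kappa,R}\subset\Gm^E$ be the group of all
$\rho$ for which there is $\lambda\in\Gm^V$ with
\begin{equation}\label{eq:group}
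\rho_e^{\kappa_e}=\lambda(e^-)/\lambda(e^+)\quad(e\in E)\qquad\text{and}\qquad\lambda R=R .
\end{equation}
Since $\Gamma$ is connected, $\rho$ determines $\lambda$ up to a scalar. By \eqref{eq:match} the group
$G_{\kappa,R}$ preserves $P_{\kappa,R}$, acting by $(X,\nu,\eta)\mapsto(X,\rho\nu,\lambda\eta)$.

\begin{prop}\label{prop:cones}
\begin{enumerate}
\item The residue cones and their faces form a rational polyhedral subdivision of $\sigma_\kappa$. It is
independent of $k$, refined by the level cones, and compatible with automorphisms and edge contractions.
\item For $\sigma=\sigma_{\kappa,R}$, the torus $T_\sigma$ is the maximal subtorus of $G_{\kappa,R}$. Its
dimension is $b-1+a$, where $b$ is the number of blocks and $a$ the number of horizontal edges.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lm:limit}, $R_h$ and $\cI(h)$ determine each other. So the subdivision in question is the one
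into domains of linearity of the concave function $\varphi_\Gamma$. In (1), only the compatibility with
contractions remains to be shown.

Suppose that $\ell_e=0$. If $e$ is a loop of $\Gamma_\infty$, it lies in every cotree, and
$\varphi_\Gamma=\varphi_{\Gamma/e}+h(e^-)$. Otherwise $e$ has a non-polar end $v$. Give every edge the height
of its lower end as weight, so that the minimal cotrees are complementary to the spanning trees of maximal
weight. No edge at $v$ is heavier than $e$. If a maximal spanning tree misses $e$, we may add $e$ and remove
the other edge at $v$ of the resulting cycle. Thus some maximal spanning tree contains $e$, and
$\varphi_\Gamma=\varphi_{\Gamma/e}$. In both cases the two functions differ by a linear function on the face
$\ell_e=0$.

The cocharacters of $G_{\kappa,R}$ are the lattice points $\ell$ in the span of $\sigma_\kappa$ for which
$\lambda=t^{-h}$ preserves $R$. By the Pl\"ucker description this means that $h(I)$ takes a single value on
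the set $\cI$ of cotrees belonging to $R$. The set $\{\ell\in\sigma_\kappa^\circ:R_h=R\}$ is non-empty and is
cut out of this linear space by strict inequalities, so it spans it. Finally, $t^{-h}$ preserves $R$ if and
only if $R$ splits along the level sets of $h$, that is, if and only if $h$ is constant on blocks. (There is a
finest splitting, because the projections belonging to two splittings commute.) The lengths of the horizontal
edges are unconstrained, and the dimension count follows.
\end{proof}

The torus $T_\sigma$ is the product of one factor $\Gm$ for each horizontal edge with a torus that rescales the
blocks and turns the prong-matchings. The latter is the \emph{block rotation torus}. So the $k$-points of
$P_{\kappa,R}/T_\sigma$ are exactly the objects of Definition~\ref{df:csd} with the given $\kappa$ and $R$.

By Proposition~\ref{prop:cones}(1) the residue cones define a modification $\Ucan\to\cU$, and we obtain a proper
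log \'etale map
\[
\beta\colon\Ums\to\Ucan .
\]
As a log stack, $\Ucan$ parameterizes stable log curves with a height function such that at each point one of
the sums $h(I)$ is smallest, in the order given by the characteristic monoid. In $\Ums$ one asks instead that
all heights be comparable.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The moduli space of canonically scaled differentials}\label{sec:construction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We define $\cC\subset\Ucan$ as the scheme-theoretic image of $\cB$ under $\beta$. It is proper over $\Lambda$ and
representable over $\Mbar$. In this section we determine its local structure and its functor of points.

\subsection{The local structure}
Let $\sigma=\sigma_{\kappa,R}$ be a residue cone and let $V_\sigma$ be its affine toric variety with dense torus
$T_\sigma$. A splitting $\Gm^E=T_\sigma\times T'$ gives a chart
\[
U=W\times_{\Aff^E}(V_\sigma\times T')
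\]
of $\Ucan$. It is smooth over $V_\sigma$, and its fiber over the fixed point $o\in V_\sigma(k)$ is the stratum
$N_\Gamma/T_\sigma$. Every geometric point of $\Ucan$ lies on such a fiber. Over $U$, the map $\beta$ is the base
change of a proper birational map $\wt V\to V_\sigma$ from a tame toric stack. The direct image of
$\cO_{\wt V}$ is $\cO_{V_\sigma}$.

\begin{thm}\label{thm:local}
We have $\cB=\beta^{-1}(\cC)$. In the chart $U$, the stack $\cC$ is smooth over $V_\sigma$ along the fiber over
$o$, and this fiber is $S=P_{\kappa,R}/T_\sigma$.
\end{thm}

\begin{proof}
Scheme-theoretic images commute with flat base change, so we may replace $\Lambda$ by $k$ in characteristic zero
and by the Witt vectors of $k$ otherwise.

Let $F\subset\wt V$ be the reduced fiber over $o$. Its strata correspond to the level cones $\tau$ with
$\tau^\circ\subset\sigma^\circ$, and all of these have $R_\tau=R$. Since $P_{\kappa,R}$ is invariant under
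$T_\sigma$, the splitting identifies it with $T_\sigma\times S$. By (B2), the stratum $\tau$ of $\cB_k$ is therefore
the product of the stratum $\tau$ of $F$ with $S$. By (B1) it is smooth, so $S$ is smooth. The boundary coordinates
of $\wt V$ are part of a coordinate system of $\cB$, and we have just seen that $\cB\to\wt V$ is smooth on their
common zero locus. Hence $\cB\to\wt V$ is smooth at all points over $F$. These points form the set $F\times S$.

Fix $w\in S(k)$. Choose coordinates $x=(x_1,\dots,x_s)$ and $y=(y_1,\dots,y_c)$ of $U$ relative to $V_\sigma$,
centered at $w$, such that $x$ restricts to coordinates on $S$. If $A$ is the complete local ring of $V_\sigma$ at
$o$, then $\wh\cO_{U,w}=A[[x,y]]$. The projection
\[
\cB\longrightarrow\wt V\times\Aff^s
\]
given by $x$ is \'etale along $F\times\{w\}$ and maps it isomorphically onto $F\times\{0\}$. It thus identifies the
formal completions along these two substacks. So, in the completion of $\Ums$ along the whole fiber $\beta^{-1}(w)$,
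the substack $\cB$ is a graph $y=\psi$, where $\psi$ is a tuple of functions on the completion of
$\wt V\times\Aff^s$ along $F\times\{0\}$. By the theorem on formal functions, $\psi\in A[[x]]^c$.

A closed substack of a proper stack over $\wh\cO_{U,w}$ is determined by its completion. Over this ring, $\cB$ is
therefore the preimage of $\{y=\psi\}\cong\Spec A[[x]]$. This preimage is a flat base change of $\wt V\to V_\sigma$,
so its scheme-theoretic image is all of $\{y=\psi\}$. Hence $\wh\cO_{\cC,w}=A[[x]]$ and $\cB=\beta^{-1}(\cC)$ near
$w$. The fiber of $\cC$ over $o$ is smooth and has the same points as $S$, so it equals $S$.
\end{proof}

It follows that $\cC$ has toroidal boundary over $\Lambda$, that $\cH$ is dense in every fiber, and that
$\cB\to\cC$ is log \'etale. Since $\Ucan$ is log \'etale over $\Mbar$, the bundle
$\Omega^1_{\cC/\Lambda}(\log D)$ is a quotient of the pullback of $\cQ$. Dually, the logarithmic tangent space of
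$\cC_k$ at the point represented by $(X,\nu)$ is
\begin{equation}\label{eq:tangent}
T_{(X,\nu)}P_{\kappa,R}\ \subset\ T_{(X,\nu)}N_\Gamma .
\end{equation}

\subsection{Families of canonically scaled differentials}
We now work with complex analytic spaces, as in \cite{LMS}. Consider a germ of a map $(B,b)\to U$ that sends $b$ to
the fiber over $o$. It gives a family of stable curves, and a map $B\to V_\sigma$ that plays the role of the
rescaling ensemble of \cite{LMS}. Absorbing units, we write the node $e$ as $u_+u_-=f_e$, where $f_e$ is the pullback
of the monomial $\rho_e$ on $V_\sigma$. A \emph{collection of rescaled differentials} consists of relative differentials
$\omega_v$, defined near $X_v$ away from the nodes and with divisors prescribed by $\mu$, such that near each node
\begin{equation}\label{eq:rescaled}
\omega_{e^\pm}=\pm\,\phi_e\,u_\pm^{\pm\kappa_e}\,du_\pm/u_\pm
\end{equation}
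for one unit $\phi_e$ on the family. Such a collection is a trivialization of a line bundle of multidegree zero. It is
unique up to a unit on $B$, and its existence is a closed condition. Its \emph{period vector} $r\in\cO_B^E$ is given by
$r_e=\frac1{2\pi i}\oint_{|u_-|=\epsilon}\omega_{e^-}$.

With $\lambda$ as in \eqref{eq:group}, consider the map $\rho\mapsto\lambda^{-1}\Phi$ from $T_\sigma$ to the
Grassmannian of $\CC^E$. By Lemma~\ref{lm:limit} it extends to $V_\sigma$, with value $R$ at $o$. It defines a subbundle
$\mathcal R\subset\cO_B^E$.

\begin{df}\label{df:family}
A \emph{family of canonically scaled differentials} over an analytic space $B$ is a map $B\to\Ucan$ whose germ at every
point admits a collection of rescaled differentials with period vector in $\mathcal R$.
\end{df}

\begin{prop}\label{prop:functor}
A map $B\to\Ucan$ is a family of canonically scaled differentials if and only if it factors through $\cC$. In particular,
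the condition does not depend on the choices made.
\end{prop}

\begin{proof}
Let $w\in U$ lie over $o$. Let $J\subset\cO_{U,w}$ be the ideal of $\cC$, and $J'$ the ideal defined by the conditions of
Definition~\ref{df:family}. At a point of $\cH$ the forms $\lambda(v)\omega_v$ glue to one differential. By Stokes' theorem
its periods $\lambda r$ along the vanishing cycles lie in $\Phi$. As $\cC$ is reduced and $\cH$ is dense in it, $J'\subset J$.

Let $\mathfrak m$ be the ideal of $o$. Modulo $\mathfrak m$, equation \eqref{eq:rescaled} becomes \eqref{eq:match}, the
periods become residues, and $\mathcal R$ becomes $R$. So $J$ and $J'$ both define $S$ in the fiber over $o$. Since $\cC$ is
flat over $V_\sigma$, we have $J\cap\mathfrak m\cO_{U,w}=\mathfrak mJ$. Hence $J=J'+\mathfrak mJ$, and $J=J'$ by Nakayama's
lemma.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Positivity of the logarithmic cotangent bundle}\label{sec:positivity}
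%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove an ampleness criterion for quotients of $\cQ$ and apply it to $\cC$. We use that, in every
characteristic, $L=\omega_\pi(\mathcal Z)$ is nef on the universal curve \cite[Theorem~0.4]{Keel} and that the class
$H=\pi_*(c_1(L)^2)$ is ample on $\Mbar$ \cite{Cornalba}.

\subsection{A lower bound for quotients}
In characteristic zero, bounds of the following kind go back to Esnault--Viehweg \cite{EV}. The Frobenius argument is in the
tradition of \cite[Section~4]{Kollar}.

\begin{lm}\label{lm:bound}
Let $\pi\colon X\to C$ be a family of stable $n$-pointed curves of genus $g$, with smooth generic fiber, over a smooth
connected projective curve. If a line bundle $N$ on $C$ receives a non-zero map from $\cQ_C=\pi_*(\omega_\pi\otimes L)$, then
$\deg N\geq L^2/(4\chi^2)$.
\end{lm}

\begin{proof}
By spreading out we may assume that the characteristic is $p>0$. Suppose that $\deg N<L^2/(4\chi^2)$, and let $F$ be a general
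fiber. The class $L+F$ is ample, because $L$ is nef and relatively ample. By duality the given map is a class
$\xi\in H^1(X,L^{-1}\otimes\pi^*N)$ with $\xi|_F\neq0$.

If $\deg N\geq0$, choose positive rational numbers $\alpha<1/(2\chi)$ and $t<L^2/(2\chi)$ with $\deg N<\alpha t$. Then
$(L-tF)^2>0$ and $(L-tF)\cdot F>0$, so there is an effective Cartier divisor $\Delta\equiv m(L-tF)$ with $m>0$. For $q=p^s$ put
$\Delta_q=\lfloor\alpha q/m\rfloor\Delta$. If $\deg N<0$, put $\Delta_q=0$. In both cases
\[
A_q=q(L-\pi^*N)-\Delta_q
\]
is numerically a combination of $L$ and $F$ whose two coefficients tend to infinity with $q$. By Fujita's vanishing theorem and
Serre duality on the Gorenstein surface $X$, we have $H^1(X,-A_q)=0$ for large $q$. Put $G=\Delta_q|_F$, so that $\deg G<q/2$.
Then $\xi|_F$ is killed by the map
\begin{equation}\label{eq:frob}
H^1(F,L^{-1})\longrightarrow H^1(F,L^{-q}(G))
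\end{equation}
induced by the $s$-th power of Frobenius. We show that this map is injective.

Let $G_i=\lfloor p^{i-s}G\rfloor$ and $M_i=L^{-p^i}|_F(G_i)$ for $0\leq i\leq s$. Note that $G_0=0$. The divisor
$G_i'=G_i-pG_{i-1}$ has coefficients between $0$ and $p-1$. A $p$-th power with poles of order less than $p$ is regular, so the
sequence
\[
0\to M_{i-1}\to \mathrm{Fr}_*M_i\xrightarrow{\ d\ }\mathrm{Fr}_*\bigl(\omega_F\otimes M_i(G'_{i,\mathrm{red}})\bigr)
\]
is exact. For $i\geq1$ the line bundle on the right has degree at most
\[
2g-2-p^i\chi+2\deg G_i\ <\ 2g-2-p^i(\chi-1)\ \leq\ 0,
\]
since $\chi\geq\max(g,1)$. It has no sections, and so $H^1(M_{i-1})\to H^1(M_i)$ is injective. The composition of these maps is
\eqref{eq:frob}, and we have a contradiction.
\end{proof}

Now let $C\to\Mbar$ be any map from a smooth connected projective curve, with generic dual graph $\Gamma$. After passing to a
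finite cover of $C$, the family is glued from generically smooth stable families $X_v\to C$ of genus $g_v$ with $n_v$ marked points.
Let $\cQ_v$, $H_v$ and $\chi_v$ be their invariants. Then $H|_C=\sum H_v$ and $\chi=\sum\chi_v$, and taking quadratic residues at the
nodes gives an exact sequence
\begin{equation}\label{eq:Qseq}
0\to\bigoplus_v\cQ_v\to\cQ_C\to\cO_C^E\to0 .
\end{equation}

\begin{prop}\label{prop:criterion}
Let $Y$ be a proper Deligne--Mumford stack over $k$ with a map $f$ to $\Mbar$, and let $Q$ be a locally free quotient of $f^*\cQ$.
Then $Q$ is nef. Suppose moreover that
\begin{itemize}
\item[(i)] the induced map from $Y$ to the Grassmann bundle $\Gr(\cQ)$ is finite, and
\item[(ii)] for every curve $C\to Y$ as above and every $v$ such that $X_v\to C$ is not isotrivial, the map $\cQ_v\to Q_C$ is not zero.
\end{itemize}
Then $\det Q-f^*H/(4\chi^2)$ is nef and $\det Q$ is ample.
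\end{prop}

\begin{proof}
Apply Lemma~\ref{lm:bound} after all finite base changes. By the Barton--Kleiman criterion, the $\QQ$-twisted bundle
$\cQ_v\langle-H_v/(4\chi_v^2)\rangle$ is nef. In particular $\cQ_v$ is nef, and by \eqref{eq:Qseq} so are $\cQ_C$ and $Q_C$.

If $X_v$ is not isotrivial, the image of $\cQ_v$ in $Q_C$ is a non-zero quotient of $\cQ_v$, so it has degree at least
$\deg H_v/(4\chi_v^2)$. The cokernel has non-negative degree because $Q_C$ is nef. Thus
\[
\deg H_v\leq4\chi_v^2\deg Q_C .
\]
This also holds for isotrivial $X_v$, where $\deg H_v=0$. Summing over $v$ gives $\deg H|_C\leq4\chi^2\deg Q_C$, which is the nefness
claim. By (i), $\det Q$ is ample relative to $\Mbar$, so $\det Q+af^*H$ is ample for large $a$. The class $\det Q$ is a convex combination,
with positive coefficients, of this ample class and the nef class just found.
\end{proof}

\subsection{First order deformations}
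Both hypotheses of the criterion will follow from the next lemma.

\begin{lm}\label{lm:deform}
Let $R$ be a residue space of $\kappa$ and let $x=(X,\nu,\eta)\in\wt P_{\kappa,R}(k)$.
\begin{enumerate}
\item The differential of $\res$ maps $T_x\wt P_{\kappa,R}$ onto $R$.
\item If the differential of $\wt P_{\kappa,R}\to\cM_{g_v,n_v}$ vanishes at $x$, then this map is constant near $x$.
\end{enumerate}
\end{lm}

\begin{proof}
We first bound the twist. Let $e$ be vertical, and let $X'$ be the connected subcurve formed by the components reached from $e^-$ by paths
that never ascend. Every edge joining $X'$ to its complement descends into $X'$, and $e$ is one of them. Summing over these edges $e'$, the
degree condition gives
\[
\sum_{e'}(\kappa_{e'}+1)=\sum_{z_j\in X'}m_j+2-2p_a(X')\ \leq\ M^++2 .
\]
Hence $\kappa_e\leq M^++1$. In characteristic $p$, all zeros of all $\eta_v$ therefore have order less than $p$. If $p$ divides $\kappa_e$,
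then equality holds throughout. In that case $X'$ is a tree of rational curves without marked poles, attached only at $e$. All flows vanish
on $e$ and on the edges of $X'$, and by Lemma~\ref{lm:limit} so do all elements of $R$.

Next we show that any variation of the residues of one $\eta_v$, with sum zero, is realized by a first order deformation of $(X_v,\eta_v)$ in
its stratum. Let $\alpha$ be a differential with at most simple poles, located at poles of $\eta_v$, that has the required variation as its
residues. Away from the zeros of $\eta_v$ we take $\eta_v+\epsilon\alpha$. At a zero of order $a$ there is a local function $\phi$ such that
$\alpha-d\phi$ vanishes to order at least $a$; in characteristic $p$ this uses $a<p$. Near that zero we take $\eta_v+\epsilon(\alpha-d\phi)$.
The Lie derivative of $\eta_v$ along the vector field $\phi/\eta_v$ is $d\phi$, so regluing by these vector fields gives the deformation.

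Now let $\dot r\in R$. By (R1), and compensating at a marked pole on each polar vertex, we can deform all the $(X_v,\eta_v)$ so that the residue
vector varies by $\dot r$ and the residues at horizontal nodes stay opposite. At a vertical node with $\kappa_e\neq0$ in $k$, equation
\eqref{eq:match} can be solved for the variation of $\nu_e$. At any other vertical node we restore \eqref{eq:match} by rescaling $\eta$ on the
tree $X'$. This affects neither the other nodes nor the residue vector. We have obtained a tangent vector to $\wt P_{\kappa,R}$, which proves (1).

For (2), let $\cH_v\subset\cM_{g_v,n_v}$ be the closed substack of the projectivized stratum of $\eta_v$ on which the residues at the nodes are
induced by an element of $R$. The map in question factors through $\cH_v$. In the previous paragraph we may prescribe the deformation at $v$ to be
a lift of any tangent vector of $\cH_v$, and choose $\dot r$ accordingly. So the differential maps onto the Zariski tangent space of $\cH_v$. If it
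vanishes, then $X_v$ is an isolated point of $\cH_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:local} and Proposition~\ref{prop:functor} give (1), (3) and the log \'etale map in (4). The positivity statements in (4) follow from
(2) by pullback. Ampleness can be tested on geometric fibers. So it remains to verify the hypotheses of Proposition~\ref{prop:criterion} for $\cC_k$
and its logarithmic cotangent bundle $Q$.

At a general point of a curve $C\to\cC_k$, the dual of $\cQ_v\to Q_C$ is, by \eqref{eq:tangent}, the differential of $P_{\kappa,R}\to\cM_{g_v,n_v}$.
Hence (ii) follows from Lemma~\ref{lm:deform}(2).

The Gauss map $\cC_k\to\Gr(\cQ)$ is proper and representable, so for (i) we need to show that its fibers are finite. A stable curve $X$ has finitely
many types $(\kappa,R)$. Let $(X,\nu,\eta)$ and $(X,\nu',\eta')$ represent two points of the same type with the same image. Then $\nu'=\rho\nu$ and
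$\eta'=\lambda\eta$, where $\rho$ and $\lambda$ satisfy the first condition in \eqref{eq:group}. Translating by $\rho^{-1}$, the equality of the two
tangent spaces \eqref{eq:tangent} reads
\[
T_{(X,\nu)}P_{\kappa,R}=T_{(X,\nu)}P_{\kappa,\lambda^{-1}R}.
\]
Take preimages in the tangent space of $\wt P_\kappa$ and apply $d\res$. By Lemma~\ref{lm:deform}(1), used at both points, we get $R=\lambda^{-1}R$.
Thus $\rho\in G_{\kappa,R}(k)$. By Proposition~\ref{prop:cones}(2), $T_\sigma(k)$ has finite index in this group. So only finitely many points of
$P_{\kappa,R}/T_\sigma$ have the given image.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Extending the construction to linear submanifolds}\label{sec:linear}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

From now on we work over $\CC$. The tangent spaces of a linear submanifold $\cN$ define a map $\cN\to\Gr(\cQ)$, and we let $\Ncan$ be the normalization
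of $\Gr(\cQ)$ in $\cN$. It is proper. Since $\cN$ is finite over $\cM_{g,n}$, the preimage of $\cM_{g,n}$ in $\Ncan$ is $\cN$. The goal of this section is
to show that the boundary of $\Ncan$ is toroidal. We use the following criterion.

\begin{thm}[Bergner \cite{Bergner}]\label{thm:bergner}
Let $D$ be a reduced divisor on a normal quasi-projective complex variety $Y$. If the sheaf $\Omega^{[1]}_Y(\log D)$ of reflexive logarithmic one-forms is
locally free and locally generated by closed forms, then $(Y,D)$ is toroidal.
\end{thm}

Let $\wh\cB=\Xi\Mbar(\mu)$ be the unprojectivized multi-scale space, a $\CC^*$-bundle over $\cB$. The cotangent bundle of its interior has a flat connection
$\nabla$ for which the differentials of periods are parallel. The frame used in the next proof is essentially that of \cite[Section~6]{CMZ}, written in terms
of the log periods of \cite{Benirschke} and \cite[Section~13.3]{LMS}.

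\begin{lm}\label{lm:connection}
The connection $\nabla$ extends to a connection with logarithmic poles on the logarithmic cotangent bundle of $\wh\cB$.
\end{lm}

\begin{proof}
Near a boundary point we use coordinates consisting of the level parameters $t_i$, the smoothing parameters of the horizontal nodes, and coordinates $z$ along
the boundary stratum. The node $e$ has the equation $u_+u_-=f_e$, and the universal differential is $\omega=s_i\omega_{(i)}$ at level $i$. Here $f_e$ and $s_i$ are
monomials. Let $2\pi\sqrt{-1}\,p_e$ be the period of $\omega$ along the vanishing cycle of $e$. It is divisible by $s_i$ whenever $e^-$ lies at level $i$ or below.

By \cite[Sections~9.2 and~13.3]{LMS} there are relative cycles $\gamma$, each attached to a level $i$ and supported at the levels $\leq i$, of the following two kinds.
Those of the first kind cross no horizontal node, and the periods of their parts at level $i$ are local coordinates on the space of twisted differentials satisfying
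the global residue condition. Of the second kind there is one for each horizontal node, attached to the level of that node, which crosses it once and crosses no other
horizontal node. Integrating across the annuli $u_+u_-=f_e$ gives
\[
\int_\gamma\omega=s_i\Psi_\gamma+\sum_e\langle\gamma,e\rangle\,p_e\log f_e ,
\]
where $\langle\gamma,e\rangle$ is the signed number of crossings and $\Psi_\gamma$ is holomorphic. For $\gamma$ of the first kind, $\Psi_\gamma$ restricts on the
boundary stratum to the period of the twisted differential. Consider the logarithmic forms
\begin{align*}
\theta_\gamma&=s_i^{-1}\Bigl(d\!\int_\gamma\omega-\sum_e\langle\gamma,e\rangle\log f_e\,dp_e\Bigr)\\
&=d\Psi_\gamma+\Psi_\gamma\,d\log s_i+\sum_e\langle\gamma,e\rangle\,\frac{p_e}{s_i}\,d\log f_e .
\end{align*}
For $\gamma$ of the first kind the last sum vanishes at our boundary point, since the edges that occur end below level $i$. The rest is $s_i^{-1}$ times the
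differential of a period of the twisted differential rescaled by the $t_j$. The $z$ and the non-zero $t_j$ are local coordinates on the space of twisted differentials.
So these forms are a basis of the span of the $dz$ and the $d\log t_j$. Modulo this span, a form of the second kind is $\pm(p_e/s_i)\,d\log f_e$ for its horizontal
node $e$, and the residue $p_e/s_i$ is not zero. Hence the $\theta_\gamma$ are a local frame. From the first expression,
\[
\nabla\theta_\gamma=-d\log s_i\otimes\theta_\gamma-\sum_e\langle\gamma,e\rangle\,d\log f_e\otimes s_i^{-1}dp_e ,
\]
and $s_i^{-1}dp_e=d(p_e/s_i)+(p_e/s_i)\,d\log s_i$ is a logarithmic form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $\wh\cN$ be the cone over $\cN$, and let $G\to\wh\cB$ be the Grassmann bundle of subspaces of dimension $\dim\wh\cN$ in the logarithmic tangent bundle. By
Lemma~\ref{lm:connection}, logarithmic tangent vectors of $\wh\cB$ have horizontal lifts to $G$, also over the boundary. Lifting the tautological subspace gives a
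subbundle $\mathcal F$ of the logarithmic tangent bundle of $G$. The tangent spaces of $\wh\cN$ are parallel, and they separate the linear branches of its image. So
they embed $\wh\cN$ in $G$ as a submanifold with tangent bundle $\mathcal F|_{\wh\cN}$. Let $\wh Y$ be the normalization of its closure, which is algebraic.

The flow of a local section of $\mathcal F$ preserves $\wh\cN$ and the boundary of $G$. Hence it lifts to $\wh Y$ and preserves the boundary there. Writing $T^{\log}$ for
logarithmic tangent sheaves, we obtain maps
\[
\mathcal F|_{\wh Y}\longrightarrow T^{\log}_{\wh Y}\longrightarrow T^{\log}_{\wh\cB}|_{\wh Y}.
\]
Their composition is the inclusion of the tautological subbundle. The middle sheaf is torsion free and agrees generically with the first. So the first map is an
isomorphism. Dividing by $\CC^*$ and by the Euler vector field, we get a proper normal compactification $Y$ of $\cN$ such that $T^{\log}_Y$ is a subbundle of the pullback
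of $T^{\log}_\cB$. By (B1), the latter is a subbundle of the pullback of $\cQ^\vee$. Thus $\Omega^{[1]}_Y(\log)$ is a locally free quotient of $\cQ_Y$, and we get a proper
map $Y\to\Ncan$ that is the identity on $\cN$.

Over the generic point of a boundary divisor of $\Ncan$, this map is given in charts by a finite cover ramified only along the boundary. It therefore identifies logarithmic
forms there. Consequently $\cQ_{\Ncan}\to\Omega^{[1]}_{\Ncan}(\log)$ is surjective in codimension one. This map factors through the tautological quotient $Q$, since it does
so generically and its target is torsion free. By reflexivity, $Q\cong\Omega^{[1]}_{\Ncan}(\log)$. The bundle $\cQ$ is locally generated by closed forms, and so
Theorem~\ref{thm:bergner}, applied to \'etale charts, shows that $\Ncan$ is toroidal.

We now apply Proposition~\ref{prop:criterion}. Hypothesis (i) holds by construction. For (ii), let $S$ be the toroidal stratum containing the generic point of the curve $C$.
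Then $\Omega^1_S$ is a subbundle of $Q|_S$. At a general point of $C$, the bundle $\cQ_v$ is spanned by the differentials of local coordinates of $\cM_{g_v,n_v}$. If they map to
zero in $Q_C$, they vanish in $\Omega^1_S$ along $C$, hence in $\Omega^1_C$. Then $X_v$ is isotrivial.

Finally, $\cC_\CC$ is normal and finite over $\Gr(\cQ)$, which gives the last claim.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The universal property and the running example}\label{sec:optimal}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Theorem~\ref{thm:optimal}. With Theorem~\ref{thm:linear} in hand, the first part is the usual comparison of minimal and canonical models.

\begin{proof}[Proof of Theorem~\ref{thm:optimal}(1)]
Write $K+D$ for the log canonical class of $\Ncan$. Choose a normal crossing compactification $(Y',\Delta')$ of $\cN$ with maps $a\colon Y'\to Y$ and $b\colon Y'\to\Ncan$.
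Pulling back logarithmic forms of top degree gives
\[
K_{Y'}+\Delta'=a^*(K_Y+\Delta)+E_a=b^*(K+D)+E_b ,
\]
where $E_a$ and $E_b$ are effective and exceptional for $a$ and $b$, respectively. So the three compactifications have the same log canonical ring. Its $\Proj$ is the coarse space
of $\Ncan$, as $K+D$ is ample.

If $K_Y+\Delta$ is nef, the negativity lemma \cite[Lemma~3.39]{KM}, applied on coarse spaces to $a$ and to $b$, gives $E_a=E_b$. Then $a^*(K_Y+\Delta)=b^*(K+D)$, so $b$ contracts
every curve contracted by $a$. By Zariski's main theorem, $b$ factors through $a$ on coarse spaces.
\end{proof}

To see that certain boundary strata are not empty, we use a result of Gendron--Tahar \cite[Theorems~1.1 and~1.2]{GT}. In a stratum with a pole of order at least two, every tuple of
residues that has sum zero and is non-zero at the simple poles is realized, provided that the genus is positive or the tuple is not zero. Since $\cH$ is not empty, the marked poles
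admit residues that have sum zero and are non-zero at the simple poles. We fix such residues.

\begin{proof}[Proof of Theorem~\ref{thm:optimal}(2)]
Attach two elliptic tails, by edges with $\kappa_e=1$, above a vertex of genus $g-2\geq1$ that carries all marked points. There are no non-zero flows, so $R=0$. By \cite{GT} there is
a differential of type $(\mu,-2,-2)$ with zero residues at the two nodes. The level structure with both tails on the top level therefore defines a non-empty divisor of $\cB$. There
are three blocks, so its image in $\cC$ has codimension two.
\end{proof}

The ratio of the differentials on the two tails varies along the fibers of this contraction. The incidence variety compactification records that ratio. So for $g\geq3$ the map from
$\cB$ to it, provided by \cite[Theorem~1.2]{LMS}, does not factor through $\cC$.

\begin{proof}[Proof of Theorem~\ref{thm:optimal}(3)]
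Consider the rhombus of Section~\ref{sec:example}. By \cite{GT} there is a differential of type $(\mu,-4,-4)$ with residues $1$ and $-1$ at the two nodes. Every elliptic curve carries
a differential of type $(2,-2)$. Hence $P_{\kappa,R}$ is not empty, and we can choose a point $w$ of the corresponding stratum of $\cC$ at which $X_{v_1}$ and $X_{v_2}$ are not isomorphic.
The automorphisms of $w$ then act trivially on the graph, and so they preserve every branch of the boundary.

The residue cone is all of $\sigma_\kappa$. By Theorem~\ref{thm:local}, a chart of $\cC$ at $w$ is smooth over the toric threefold of the cone over a quadrilateral. The two boundary
branches given by opposite rays meet in codimension three, so neither is the support of a Cartier divisor.

Suppose that $\cH$ had an orbifold compactification with normal crossing boundary and ample log canonical class. By (1), its coarse space would be that of $\cC$, which would then have
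finite quotient singularities. The image of each of the two branches would be $\QQ$-Cartier near $w$. Pulling back to the chart, each branch would be the support of a Cartier divisor.
This is a contradiction.
\end{proof}

\end{document}
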